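\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\cross}{cr}
\DeclareMathOperator{\cofib}{cofib}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{The homotopy embedding dimension of simply connected complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the least integer $h(n)$ such that every simply connected finite complex of dimension $n$ embeds up to homotopy type in $\R^{h(n)}$. Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. We prove that $h(n)=2n-\alpha(n)/2+O(\log\log n)$ for almost all $n$, and we determine $h(n)$ to within one when $n$ is divisible by a sufficiently large power of $2$. Both bounds come from the $C_2$-equivariant square of a parametrized spectrum.
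\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite complex embeds up to homotopy type in $\R^m$ if it is homotopy equivalent to a compact smooth $m$-dimensional submanifold of $\R^m$. Finding the least such $m$ is a classical problem. We consider the least value $h(n)$ that works for all simply connected finite complexes of dimension at most $n$.

The embedding theorem of Stallings and Wall \cite{St} \cite{W1} gives $h(n)\leq 2n-1$ for $n\geq 4$. Hilton and Spanier \cite{HS} and Cooke \cite{Ck} treated complexes with few cells. Connolly and Williams \cite{CW} classified embeddings of highly connected complexes, and Habegger \cite{Hab} studied the first obstruction to going below the Stallings--Wall dimension. Klein \cite{K2} recast the problem in fiberwise homotopy theory. As far as we know, the published upper bounds that apply to every simply connected complex differ from $2n$ only by a constant.

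The classical lower bounds come from Thom's conditions on the conjugate Steenrod squares \cite{T}. Every $n$-dimensional complex satisfies these conditions when $m\geq 2n-\alpha(n)+1$, where $\alpha(n)$ is the number of ones in the binary expansion of $n$. This is also the dimension in the embedding conjecture for closed manifolds, whose counterpart for immersions is Cohen's theorem \cite{Co1} \cite{Co2}. One might therefore expect $2n-h(n)$ to be close to $\alpha(n)$.

It is in fact close to half of that. Theorem~\ref{thm:lower} shows that
\begin{equation}\label{eq:lower}
h(n)\geq 2n-\left\lceil \alpha(n)/2\right\rceil
\end{equation}
whenever $\alpha(n)\geq 2$. Theorem~\ref{thm:upper} is an upper bound that depends on the binary expansions of the integers near $n$. It implies that
\[
h(n)\leq 2n-\left\lceil \alpha(n)/2\right\rceil+1
\]
if $\alpha(n)\geq 3$ and $n$ is divisible by a power of $2$ greater than $3(\alpha(n)+1)^2$. It also implies that
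\[
h(n)=2n-\alpha(n)/2+O(\log\log n)
\]
on a set of integers of density one (Corollary~\ref{cor:main}). We do not determine $h(n)$ for every $n$. Remark~\ref{rmk:remaining} describes what is left.

For the lower bound, consider a codimension zero submanifold $M$ and a class $U$ in $H^*(M,\partial M)$. If a class $c$ annihilates $U$, then $c$ times the equivariant square of $U$ vanishes non-equivariantly, so it is divisible by the Euler class of the sign representation. We arrange for $r$ classes to annihilate $U$ coherently. This gives divisibility by the $r$th power of the Euler class. A class of degree $2$ accounts for two binary digits of $n$, which explains the factor $1/2$.

For the upper bound, we use a quadratic obstruction in the style of the geometric Hopf invariant of Crabb and Ranicki \cite{Cr} \cite{CR}, applied to Klein's dualizing spectrum \cite{K1}. The passage from its vanishing to an embedding combines metastable desuspension \cite{K3} \cite{He} with a construction of Browder \cite{B}.

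The main work is to prove that the obstruction vanishes. We never compute it for a particular complex. Instead, we view it as a natural transformation on the category of all spaces equipped with a parametrized spectrum. Its target has a finite filtration, and on each layer an adjunction reduces the problem to Eilenberg--Mac~Lane spaces. There the binary digits of $n$ rule out all natural transformations, by a weighted form of Pirashvili's vanishing lemma \cite{P} \cite{FLS}. The underlying link between binary digits and instability goes back to Serre \cite{Se}, and it is also the basis of \cite{BG}.

\subsection{Organization}

Section~\ref{sec:lower} proves the lower bound and is independent of the rest. Section~\ref{sec:obstruction} defines the obstruction, and Section~\ref{sec:embedding} produces an embedding when it vanishes. Section~\ref{sec:weight} contains the vanishing result for Eilenberg--Mac~Lane spaces, which is applied to the obstruction in Section~\ref{sec:vanishing}. Section~\ref{sec:h} draws the conclusions about $h(n)$.

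\subsection{Notation}

We work with $\infty$-categories, and we form functor categories in a larger universe when necessary. Our conventions are the following.
\begin{enumerate}
\item $H$ is the Eilenberg--Mac~Lane spectrum $H\F_2$. Homology and cohomology have coefficients in $\F_2$, except in Section~\ref{sec:embedding}, where they are integral.
\item $\chi$ is the conjugation of the Steenrod algebra.
\item $\sigma$ is the sign representation of $C_2$, and $t\in H^1(BC_2)$ is its Euler class.
\item $\otimes$ is the smash product of spectra. We omit $\Sigma^\infty$ when smashing a pointed space with a spectrum.
\item A spectrum is $k$-connective if its homotopy vanishes below degree $k$, and $k$-truncated if its homotopy vanishes above degree $k$. The category of connective $k$-truncated spectra is $\Sp_{[0,k]}$. For functors, these terms and the truncations $\tau_{\geq k}$ and $\tau_{\leq k}$ are understood objectwise.
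\item A parametrized spectrum over $X$ is a functor $L\colon X\to\Sp$, and $X^L$ is its colimit. We use the same notation for functors to pointed spaces. A spectrum also denotes the corresponding constant functor.
\item The Thom diagonal $X^L\to X_+\otimes X^L$ is the colimit of the canonical map $L\to X^L$.
\item $\map$ is the mapping spectrum, and $\Map$ is the mapping space.
\item Filtrations are decreasing, and $\gr^jF$ is the cofiber of $F_{j+1}\to F_j$.
\end{enumerate}

\section{Complexes that do not embed}\label{sec:lower}

In this section, parametrized spectra take values in $H$-modules, and tensor products are formed over $H$. If $L$ is parametrized over $X$, then the swap action makes $L\otimes L$ into a parametrized $H$-module over $X\times BC_2$.

\begin{lemma}\label{lem:divide}
Let $c\in H^p(X)$, and let $\epsilon\colon L\to H$ be the fiber of the corresponding map $c\colon H\to\Sigma^pH$ over $X$. There is an equivariant map $b\colon L\otimes L\to\Sigma^{p-1}H$ such that
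\[
t\cdot b=c\cdot(\epsilon\otimes\epsilon).
\]
\end{lemma}

\begin{proof}
The cofiber of $t\colon\Sigma^{-1}H\to H$ is coinduced from the trivial group. So an equivariant map to $\Sigma^pH$ is divisible by $t$ if its underlying map is null. The underlying map of $c\cdot(\epsilon\otimes\epsilon)$ is $(c\epsilon)\otimes\epsilon$, which is null.
\end{proof}

\begin{lemma}\label{lem:block}
Suppose that $p=\alpha(n)\geq 2$, and let $c$ be the fundamental class of $K(\F_2,p)$. There is a class $\mu\in H_n(K(\F_2,p))$ such that
\[
c\cap\mu=0\qquad\text{and}\qquad\langle\chi(\Sq^{n-p})c,\mu\rangle=1.
\]
\end{lemma}

\begin{proof}
We must show that $y=\chi(\Sq^{n-p})c$ is not in the ideal generated by $c$. The total operation $\chi(\Sq)$ is multiplicative, and it takes a class $x$ of degree one to $\sum_a x^{2^a}$. Pull back $c$ to $x_1\cdots x_p$ in the cohomology of $(BC_2)^p$. Then $y$ becomes the sum of all monomials $x_1^{2^{a_1}}\cdots x_p^{2^{a_p}}$ of degree $n$. Such monomials exist, so $y\neq 0$.

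By \cite{Se}, the cohomology of $K(\F_2,p)$ is polynomial, with $c$ as one of the generators, and every Steenrod operation on $c$ is a sum of $2^a$th powers of generators. If $y$ were divisible by $c$, it would therefore equal $c^{2^a}$ for some $a$. This would give $\alpha(n)=\alpha(p)<p$.
\end{proof}

\begin{thm}\label{thm:lower}
Let $q\geq 1$, and suppose that $\alpha(n)\geq q+1$. There is a $q$-connected finite complex of dimension $n$ that embeds up to homotopy type in $\R^m$ only if
\[
m\geq 2n-\alpha(n)+\left\lfloor\frac{\alpha(n)}{q+1}\right\rfloor.
\]
\end{thm}

\begin{proof}
Let $r=\lfloor\alpha(n)/(q+1)\rfloor$. By distributing the binary digits of $n$, write $n=n_1+\cdots+n_r$ so that the numbers $p_i=\alpha(n_i)$ are at least $q+1$ and have sum $\alpha(n)$. Let $c_i$ be the fundamental class of $X_i=K(\F_2,p_i)$. Lemma~\ref{lem:divide} provides $L_i$, $\epsilon_i$, and $b_i$, and Lemma~\ref{lem:block} provides $\mu_i\in H_{n_i}(X_i)$. Since $c_i\cap\mu_i=0$, the class $\mu_i$ lifts to $\pi_{n_i}X_i^{L_i}$.

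Let $X=\prod X_i$, and form the external products
\[
L=\bigotimes L_i,\quad \epsilon=\bigotimes\epsilon_i,\quad b=\bigotimes b_i,\quad x=c_1\cdots c_r,\quad \mu=\mu_1\times\cdots\times\mu_r.
\]
Then $\mu$ lifts along $\epsilon$ to $\pi_nX^L$, and we have
\begin{equation}\label{eq:two}
t^r\cdot b=x\cdot(\epsilon\otimes\epsilon),\qquad \langle\chi(\Sq^{n-\alpha(n)})x,\mu\rangle=1.
\end{equation}
Let $K$ be the $n$-skeleton of a CW model of $X$ with finitely many cells in each dimension. It is $q$-connected. Since $L$ is connective, $\mu$ lifts further to $\pi_nK^L$.

Suppose that $M\subset\R^m$ is a compact codimension zero submanifold homotopy equivalent to $K$, and put $k=m-n$. Pull back all of the above data to $M$. Poincar\'e--Lefschetz duality with coefficients in $L$ \cite{MS} turns the lift of $\mu$ into a section $\widetilde U$ of $\Sigma^kL$ over $M$, trivialized over $\partial M$. Let $U\in H^k(M,\partial M)$ be its image under $\epsilon$. Then $U\cap[M]$ maps to $\mu$.

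The square $\widetilde U\otimes\widetilde U$ is an equivariant section of $\Sigma^{2k}L\otimes L$, trivialized over $\partial M$. Its image under $\epsilon\otimes\epsilon$ is the total Steenrod square $\sum_jt^{k-j}\Sq^jU$. By the first equation in \eqref{eq:two}, the element
\[
x\cdot\sum_j t^{k-j}\Sq^jU\in H^*(M,\partial M)[t]
\]
is divisible by $t^r$. Hence $x\cdot\Sq^jU=0$ for $j>k-r$.

On the other hand, the collapse map $S^m\to M/\partial M$ shows that Steenrod operations of positive degree into $H^m(M,\partial M)$ vanish. The identity $x\cdot\Sq\, U=\Sq(\chi(\Sq)x\cdot U)$ and the second equation in \eqref{eq:two} give
\[
\langle x\cdot\Sq^{n-\alpha(n)}U,[M]\rangle=\langle\chi(\Sq^{n-\alpha(n)})x\cdot U,[M]\rangle=1.
\]
Therefore $n-\alpha(n)\leq k-r$.
\end{proof}

The case $q=1$ is inequality \eqref{eq:lower}.

\section{The quadratic obstruction}\label{sec:obstruction}

For a spectrum $Z$, let $Q(Z)$ be the categorical fixed points of the norm $N_e^{C_2}Z$ \cite{HHR}, and let $D(Z)=(Z\otimes Z)_{hC_2}$. The geometric fixed points of the norm are $Z$, so there is a natural cofiber sequence
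\begin{equation}\label{eq:Q}
D(Z)\longrightarrow Q(Z)\longrightarrow Z.
\end{equation}
For a pointed space $A$, the diagonal of $A$ gives a natural section $\delta_A\colon\Sigma^\infty A\to Q(\Sigma^\infty A)$ of the second map.

Let $L$ be a parametrized spectrum over $X$. Define a spectrum with $C_2$-action by
\[
C(X,L)=\cofib\left(X^{L\otimes L}\longrightarrow X^L\otimes X^L\right),
\]
where the map is induced by the diagonal of $X$. By \eqref{eq:Q}, the assembly maps for $D$ and for $Q$ have the same cofiber. We obtain a natural cofiber sequence
\begin{equation}\label{eq:assembly}
X^{Q(L)}\longrightarrow Q(X^L)\longrightarrow C(X,L)_{hC_2}.
\end{equation}

\begin{defn}
For $n\geq 0$ and $\mu\colon S^n\to X^L$, let $\nu(\mu)=Q(\mu)\circ\delta_{S^n}$. This is a lift of $\mu$ to $Q(X^L)$. The obstruction
\[
e(\mu)\in\pi_nC(X,L)_{hC_2}
\]
is the image of $\nu(\mu)$ under \eqref{eq:assembly}.
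\end{defn}

We will apply this to the suspension $\Sigma^k\mu\in\pi_{n+k}X^{\Sigma^kL}$.

\begin{lemma}\label{lem:suspend}
Let $0\leq d\leq n$, and let $C(X,L)\to J$ be an equivariant map with $(d+1)$-connective fiber. If $e(\mu)$ maps to zero in $\pi_nJ_{hC_2}$, then $e(\Sigma^{n-d}\mu)=0$.
\end{lemma}

\begin{proof}
Put $k=n-d$ and $C=C(X,L)$. We have $C(X,\Sigma^kL)\simeq S^{k+k\sigma}\otimes C$. The diagonal of $S^{n+k}$ is the smash product of the diagonals of $S^k$ and $S^n$. Thus $e(\Sigma^k\mu)$ is the image of $\Sigma^ke(\mu)$ under the inclusion $S^k\to S^{k+k\sigma}$. It follows that $e(\Sigma^k\mu)$ is in the kernel of
\[
\pi_{n+k}(S^{k+k\sigma}\otimes C)_{hC_2}\longrightarrow\pi_{n+k}(S^{k+k\sigma}\otimes J)_{hC_2}.
\]
The fiber of this map of spectra is $(2k+d+1)$-connective, and $2k+d=n+k$. So the kernel is zero.
\end{proof}

\section{The construction of embeddings}\label{sec:embedding}

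Throughout this section, $K$ is a simply connected finite complex of dimension at most $n$, where $n\geq 2$.

\subsection{The dualizing spectrum}

Since $K$ is finite, the functor $F\mapsto K^F$ on parametrized spectra preserves limits as well as colimits. So it has a left adjoint. Let $L_K$ be the value of this adjoint on $S^n$, and let $\mu_K\colon S^n\to K^{L_K}$ be the unit. Up to suspension, $L_K$ is the dualizing spectrum of \cite{K1}. By definition, evaluation on $\mu_K$ is an equivalence
\begin{equation}\label{eq:corep}
\map(L_K,F)\simeq\map(S^n,K^F).
\end{equation}

\begin{lemma}\label{lem:dualizing}
\mbox{}
\begin{enumerate}
\item $L_K$ is connective.
\item The composite $S^n\to K^{L_K}\to K_+\otimes K^{L_K}$ of $\mu_K$ with the Thom diagonal is a Spanier--Whitehead duality.
\end{enumerate}
\end{lemma}

\begin{proof}
If $F$ is $(-1)$-truncated, then $K^F$ is $(n-1)$-truncated, so every map $L_K\to F$ is null. This proves (1). Part (2) is \eqref{eq:corep} for constant $F$.
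\end{proof}

\subsection{Desuspension}

By a \emph{coalgebra} we mean a spectrum $Z$ together with a section $\delta$ of $Q(Z)\to Z$. A map of coalgebras $(Z',\delta')\to(Z,\delta)$ is a map $f\colon Z'\to Z$ together with a path from $Q(f)\delta'$ to $\delta f$ in the space of lifts of $f$ to $Q(Z)$. These are the $2$-truncated Tate coalgebras of Heuts \cite{He}; see also \cite{K3} and \cite{N}.

Colimits of coalgebras are computed on underlying spectra, with the section given by the assembly map. Hence the functor $A\mapsto(\Sigma^\infty A,\delta_A)$ preserves colimits. Its right adjoint $R$ takes $Z$ to the space of coalgebra maps from $\Sigma^\infty S^0$ to $Z$. So there is a natural fiber sequence
\begin{equation}\label{eq:R}
R(Z)\longrightarrow\Omega^\infty Z\longrightarrow\Omega^\infty D(Z).
\end{equation}
When $Z=\Sigma^\infty A$, the second map is the stable James--Hopf invariant, and $R\Sigma^\infty A$ is the second stage of the Goodwillie tower of $A$. We use the metastable EHP theorem in the following form.

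\begin{thm}[{\cite{Mi} \cite{Cr} \cite{He}}]\label{thm:EHP}
If $A$ is $(k-1)$-connected and $k\geq 2$, then the unit $A\to R\Sigma^\infty A$ is $(3k-3)$-connected.
\end{thm}

\begin{lemma}\label{lem:counit}
Let $k\geq 3$.
\begin{enumerate}
\item $R$ takes $c$-connected maps of $k$-connective coalgebras to $c$-connected maps.
\item If $Z$ is a $k$-connective coalgebra, then $R(Z)$ is $(k-1)$-connected, and the counit $\Sigma^\infty R(Z)\to Z$ is $(3k-3)$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
If $f$ is a $c$-connected map of $k$-connective spectra, then $D(f)$ is $(c+k)$-connected. Together with \eqref{eq:R}, this gives (1) and the connectivity of $R(Z)$.

Now let $f$ be the counit. The map $R(f)$ is a left inverse to the unit at $R(Z)$, so it is $(3k-3)$-connected by Theorem~\ref{thm:EHP}. If $f$ is $c$-connected, then \eqref{eq:R} shows that $f$ is $\min(3k-3,c+k)$-connected. Start with $c=k-1$ and iterate.
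\end{proof}

\subsection{Poincar\'e embeddings}

We need the simply connected case of the codimension one splitting theorem.

\begin{thm}[{\cite[Theorem 12.1]{W2}}]\label{thm:split}
Let $(Y_1,Y_0)$ and $(Y_2,Y_0)$ be finite Poincar\'e pairs of dimension $m\geq 6$, with $Y_0$, $Y_1$, and $Y_2$ simply connected. If $Y_1\cup_{Y_0}Y_2$ is homotopy equivalent to $S^m$, then $S^m$ is the union of two compact smooth submanifolds along their common boundary, homotopy equivalent to $Y_1$ and $Y_2$ respectively.
\end{thm}

The next lemma is Browder's construction \cite{B}, with the sphere bundle replaced by a general fibration.

\begin{lemma}\label{lem:Browder}
Let $E$ be a functor from $K$ to simply connected pointed spaces, and let $m\geq 6$. Suppose that $\mu\colon S^{m-1}\to K^E$ is a map of spaces whose composite with the Thom diagonal is stably a Spanier--Whitehead duality between $K_+$ and $K^E$. Then $K$ embeds up to homotopy type in $\R^m$.
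\end{lemma}

\begin{proof}
Let $Y_0\to K$ be the fibration classified by $E$. It has a section, with cofiber $K^E$. The cofiber of $Y_0\to K$ is $\Sigma K^E$, compatibly with Thom diagonals. Hence $\Sigma\mu$ gives a class in $H_m(K,Y_0)$, and the duality hypothesis says that $(K,Y_0)$ is a Poincar\'e pair with this fundamental class.

Let $Y_2=K^E\cup_\mu D^m$, and map $Y_0$ to $Y_2$ through $K^E$. The homotopy pushout $K\cup_{Y_0}K^E$ is contractible. Therefore
\[
K\cup_{Y_0}Y_2\simeq Y_2/K^E\simeq S^m.
\]
Collapsing $Y_2$ gives the map $\pm\Sigma\mu$ from $S^m$ to $\Sigma K^E$, so an orientation of $S^m$ restricts to the fundamental class of $(K,Y_0)$. The five lemma now shows that $(Y_2,Y_0)$ is also a Poincar\'e pair.

All of these spaces are simply connected with finitely generated total homology, so they are homotopy finite. Theorem~\ref{thm:split} gives a proper compact codimension zero submanifold of $S^m$ that is homotopy equivalent to $K$.
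\end{proof}

\begin{prop}\label{prop:embed}
Suppose that $2k\geq n+4$ and that $e(\Sigma^k\mu_K)=0$. Then $K$ embeds up to homotopy type in $\R^{n+k+1}$.
\end{prop}

\begin{proof}
Put $Z=\Sigma^kL_K$ and $\mu=\Sigma^k\mu_K$. By \eqref{eq:corep}, the space of sections of $Q(Z)\to Z$ is equivalent to the space of lifts of $\mu$ to $K^{Q(Z)}$. By hypothesis and \eqref{eq:assembly}, the lift $\nu(\mu)$ of $\mu$ to $Q(K^Z)$ comes from such a lift. We can therefore regard $Z$ as a functor from $K$ to coalgebras in such a way that $\mu\colon\Sigma^\infty S^{n+k}\to K^Z$ is a map of coalgebras.

Let $E=R\circ Z$. Lemma~\ref{lem:counit} shows that $\Sigma^\infty E\to Z$ is objectwise $(3k-3)$-connected, so the same holds for $\Sigma^\infty K^E\to K^Z$. By Theorem~\ref{thm:EHP} and Lemma~\ref{lem:counit}, the composite
\[
K^E\longrightarrow R\Sigma^\infty K^E\longrightarrow R(K^Z)
\]
is $(3k-3)$-connected. Since $3k-3>n+k$, the map $\mu$ comes from a map of spaces $S^{n+k}\to K^E$.

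It remains to remove the homology of $K^E$ above degree $n+k$. By Lemma~\ref{lem:dualizing},
\[
\widetilde H_j(K^E)\cong H_j(K^Z)\cong H^{n+k-j}(K)
\]
for $j\leq n+k$. These groups are finitely generated, and the one in degree $n+k$ is $\Z$. Regard functors from $K$ to pointed spaces as pointed $\Omega K$-spaces. Attaching a free $j$-cell to such a functor $E'$ attaches one $j$-cell to $K^{E'}$. For a map $E'\to E$ of functors with simply connected values, the first non-zero relative homotopy group of the values is the first non-zero group $H_j(K^E,K^{E'})$. This follows from the Hurewicz theorem and the Serre spectral sequence, because $K$ is simply connected.

The construction of minimal cell structures \cite[Proposition 4C.1]{Hat} therefore applies. It gives a map $E'\to E$, where $E'$ has finitely many free cells in dimensions $k$ through $n+k$, such that $K^{E'}\to K^E$ is a homology isomorphism through degree $n+k$. No cells of dimension $n+k+1$ are needed because the top group is free.

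Now $K^{E'}\to K^E$ is $(n+k)$-connected, so $\mu$ lifts to $K^{E'}$. The map $\Sigma^\infty K^{E'}\to K^Z$ is an equivalence that respects Thom diagonals. By Lemma~\ref{lem:dualizing}(2), we may apply Lemma~\ref{lem:Browder} to $E'$ with $m=n+k+1$.
\end{proof}

\section{Functors of bounded weight}\label{sec:weight}

If $U$ is left adjoint to $V$, and $F$ and $G$ are functors to spectra on the appropriate categories, then the unit and counit give an equivalence
\begin{equation}\label{eq:adj}
\map(F,G\circ U)\simeq\map(F\circ V,G).
\end{equation}
We will use this several times.

Let $\cA$ be the additive $\infty$-category of $2$-connective $H\Z$-modules with finitely generated homotopy groups. For a functor $G\colon\cA\to\Sp$, the spectrum $G(Y_1\oplus\cdots\oplus Y_s)$ splits naturally as a sum of cross effects, one for each subset of the variables. Write $\cross_sG(Y_1,\dots,Y_s)$ for the summand that involves all of the variables.

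\begin{defn}
A functor $G\colon\cA\to\Sp$ has \emph{weight at most $w$} if $\cross_sG(Y_1,\dots,Y_s)$ is zero whenever $s\geq 1$, each $Y_i$ is $c_i$-connective, and $c_1+\cdots+c_s>w$.
\end{defn}

Since cross effects are natural summands, this condition is preserved by Postnikov truncation, by homotopy orbits, and by smashing with a fixed spectrum.

We regard abelian groups as Eilenberg--Mac~Lane spectra. Say that a functor $\Psi$ from $\cA$ to $\F_2$-vector spaces is \emph{$c$-supported} if $\Psi(0)=0$ and $\Psi(\tau_{\geq c}Y)\to\Psi(Y)$ is always an isomorphism. The first two steps in the proof of the next lemma are Pirashvili's argument \cite{P}.

\begin{lemma}\label{lem:orthogonal}
Suppose that $\Psi_i$ is $c_i$-supported for $1\leq i\leq s$, and that $G$ has weight at most $w$. If $c_1+\cdots+c_s>w\geq 0$, then $\map(\Psi_1\otimes_{\F_2}\cdots\otimes_{\F_2}\Psi_s,G)=0$.
\end{lemma}

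\begin{proof}
Let $B(Y_1,\dots,Y_s)=\Psi_1(Y_1)\otimes_{\F_2}\cdots\otimes_{\F_2}\Psi_s(Y_s)$. The direct sum $\cA^s\to\cA$ is left adjoint to the diagonal. By \eqref{eq:adj}, the spectrum in question is $\map(B,G\circ\oplus)$.

Each summand of $G\circ\oplus$ other than $\cross_sG$ factors through a projection $\cA^s\to\cA^{s-1}$. The right adjoint of this projection inserts $0$, and $B$ vanishes on its image. By \eqref{eq:adj}, these summands contribute nothing.

Finally, let $\iota$ be the inclusion of the full subcategory of $\cA^s$ on which each $Y_i$ is $c_i$-connective. Its right adjoint $\tau$ takes connective covers, and $B\simeq B\iota\tau$. A third use of \eqref{eq:adj} gives
\[
\map(B,\cross_sG)\simeq\map(B\iota,(\cross_sG)\iota)=0.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:EM}
Let $\mathcal H_m$ be the functor $Y\mapsto H_m(\Omega^\infty Y)$ on $\cA$. If $G$ has weight at most $w$, and $\alpha(m)>w\geq 0$, then $\map(\mathcal H_m,G)=0$.
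\end{prop}

\begin{proof}
The homology of $\Omega^\infty Y$ is a connected bicommutative Hopf algebra. Filter it by powers of the augmentation ideal. The associated graded Hopf algebra is commutative and primitively generated, so it is the restricted enveloping algebra of its space $V(Y)$ of primitives \cite{MM}. The Poincar\'e--Birkhoff--Witt filtration of the latter has associated graded $\Lambda(V(Y))$. Thus $\mathcal H_m$ has a finite natural filtration whose quotients are sums of functors
\begin{equation}\label{eq:exterior}
\bigotimes_i\Lambda^{r_i}(V_i),\qquad\sum_i ir_i=m,
\end{equation}
where $V_i$ is the part of $V$ in degree $i$. Each $V_i$ preserves finite direct sums.

We claim that $V_i$ is $\alpha(i)$-supported. An object of $\cA$ splits as the sum of its Postnikov layers. So it suffices to show that $V_i(\Sigma^jH\pi)=0$ when $\pi$ is cyclic and $2\leq j<\alpha(i)$. By \cite{Se}, the cohomology of $K(\pi,j)$ is polynomial on generators whose degrees have the form $g=1+2^{a_1}+\cdots+2^{a_{j-1}}$. In particular, $\alpha(g)\leq j$. Comparing Poincar\'e series gives
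\[
\prod_i(1+z^i)^{\dim V_i}=\prod_g\frac{1}{1-z^g}=\prod_g\prod_{a\geq 0}(1+z^{2^ag}).
\]
The exponents in a product of this form are unique, which proves the claim.

The functor $\Lambda^r$ is a natural retract of the tensor product of the functors $\Lambda^{2^a}$, where $2^a$ runs through the binary expansion of $r$. Indeed, comultiplication followed by multiplication is an odd multinomial coefficient. Hence \eqref{eq:exterior} is a retract of a tensor product of functors $\Lambda^{2^{a_l}}(V_{i_l})$ with $\sum_l2^{a_l}i_l=m$. The $l$th factor is $\alpha(i_l)$-supported, and
\[
\sum_l\alpha(i_l)\geq\alpha(m)>w.
\]
Now apply Lemma~\ref{lem:orthogonal}.
\end{proof}

\section{Vanishing of the obstruction}\label{sec:vanishing}

This section is devoted to the following result.

\begin{thm}\label{thm:vanishing}
Let $d\geq 2$. Suppose that every integer $m$ with
\[
n-12d^2\leq m\leq n+d
\]
is positive and satisfies $\alpha(m)\geq 2d-1$. Let $X$ be a simply connected space of finite type, let $L$ be a connective parametrized spectrum over $X$, and let $\mu\in\pi_nX^L$. Then $e(\Sigma^{n-d}\mu)=0$.
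\end{thm}

Fix such $n$ and $d$. The interval in the theorem contains no power of $2$, so
\begin{equation}\label{eq:large}
n>24d^2.
\end{equation}

Let $\cC$ be the $\infty$-category of pairs $(X,L)$, where $X$ is a pointed simply connected space of finite type and $L\colon X\to\Sp_{[0,2d-1]}$. A morphism is a pointed map $f\colon X\to X'$ together with a map $L\to f^*L'$. There is an adjunction between $\cC$ and $\cA\times\Sp_{[0,2d-1]}$, with left and right adjoints
\begin{equation}\label{eq:UV}
U(X,L)=(H\Z\otimes X,\ \tau_{\leq 2d-1}X^L),\qquad V(Y,P)=(\Omega^\infty Y,P).
\end{equation}

We will express the obstruction by a natural transformation $\Phi\to\Theta/4^d$ of functors on $\cC$. The layers of $\Theta$ will factor through $U$ and have weight at most $2d-2$, while $\Phi\circ V$ will be built from the functors $\mathcal H_m$.

\subsection{Truncation of filtered functors}

We use the following case of Beilinson's truncation \cite{Be}.

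\begin{lemma}\label{lem:Beilinson}
Let $F$ be a functor to spectra, or to spectra with $C_2$-action, with a finite filtration $0=F_\ell\to\cdots\to F_0=F$. For each integer $p$, there is a cofiber sequence $F'\to F\to F''$ of filtered functors such that
\[
\gr^jF'=\tau_{\geq p-j}\gr^jF,\qquad \gr^jF''=\tau_{\leq p-j-1}\gr^jF.
\]
In particular, $F'$ is $(p-\ell+1)$-connective and $F''$ is $(p-1)$-truncated.
\end{lemma}

\begin{proof}
Put $F''_\ell=0$. Given $F_{j+1}\to F''_{j+1}$, let $P_j$ be the pushout of $F_j\leftarrow F_{j+1}\to F''_{j+1}$, and put $F''_j=\tau_{\leq p-j-1}P_j$. The fiber $F''_{j+1}$ of $P_j\to\gr^jF$ is $(p-j-2)$-truncated, so this map is an equivalence on $\tau_{\geq p-j}$. Hence $\gr^jF''$ is as claimed. Let $F'$ be the fiber of $F\to F''$.
\end{proof}

\subsection{The target}

Say that a functor on $\cC$ is \emph{small} if it has the form $G\circ U$, where $G(-,P)$ has weight at most $2d-2$ for every $P$. For a functor to spectra with $C_2$-action, we require $G$ to take values in spectra with $C_2$-action, and the weight refers to underlying spectra.

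\begin{prop}\label{prop:J}
There is a natural equivariant map $C(X,L)\to J(X,L)$ on $\cC$ such that:
\begin{enumerate}
\item Its fiber is $(d+1)$-connective.
\item $J$ is connective and $(2d-1)$-truncated.
\item $J$ has a filtration $0=J_d\to\cdots\to J_0=J$ with small layers.
\end{enumerate}
\end{prop}

\begin{proof}
We first resolve $L$ by constant functors. Put $L_0=L$ and $T_b=X^{L_b}$, and let $L_{b+1}$ be the fiber of $L_b\to T_b$. Let $x$ be the base point. If $L_b$ is $b$-connective, then the cofiber of $L_b(x)\to T_b$ is $(b+2)$-connective, because $X$ is simply connected. So $L_b$ is $b$-connective by induction.

The spectrum $T_{b+1}$ is the fiber of the Thom diagonal $T_b\to X_+\otimes T_b$, which is a section of the projection to $T_b$. Hence there are natural equivalences
\begin{equation}\label{eq:Tb}
T_b\simeq(\Sigma^{-1}\Sigma^\infty X)^{\otimes b}\otimes X^L.
\end{equation}
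The filtered objects $L_\bullet$ and $T_\bullet$ have layers $\gr^bL=T_b$ and $\gr^bT=X_+\otimes T_b$.

Let $I$ be the fiber of $S^0\to H\Z$. It is $1$-connective. Its powers $I^{\otimes i}$ form a filtration $I_\bullet$ of $S^0$ with layers $H\Z\otimes I^{\otimes i}$. We give $I_\bullet$ the trivial action. Using the tensor product of filtered objects, define filtered spectra with $C_2$-action by
\begin{align*}
A_\bullet&=\cofib\left(L_\bullet(x)\otimes L_\bullet(x)\to X^{L_\bullet\otimes L_\bullet}\right)\otimes I_\bullet,\\
B_\bullet&=\cofib\left(L_\bullet(x)\otimes L_\bullet(x)\to T_\bullet\otimes T_\bullet\right)\otimes I_\bullet.
\end{align*}
All filtrations are constant in non-positive degrees. For $c\geq 0$, both $A_c$ and $B_c$ are $(c+2)$-connective. Their layers are
\[
\gr^cA=X\otimes W_c,\qquad\gr^cB=(X\times X)\otimes W_c,
\]
where
\[
W_c=\bigoplus_{b+b'+i=c}T_b\otimes T_{b'}\otimes H\Z\otimes I^{\otimes i}.
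\]

The diagonal gives a map $A_\bullet\to B_\bullet$, and $C(X,L)$ is the cofiber of $A_0\to B_0$. Filter $C=C(X,L)$ by
\[
C_c=\cofib(A_c\to B_c\to B_{c-1}).
\]
Then $C_c$ is $(c+1)$-connective. The shift map $B_\bullet\to B_{\bullet-1}$ is canonically null on layers, so
\[
\gr^cC\simeq\gr^{c-1}B\oplus\Sigma\,\gr^cA.
\]
The purpose of the shift is to remove the diagonal of $X$ from this formula.

Put $Y=H\Z\otimes X$. We have $\Sigma^\infty_+X\simeq S^0\oplus\Sigma^\infty X$ naturally, and base change to $H\Z$ is symmetric monoidal. By \eqref{eq:Tb}, the spectrum $\gr^cC$, with its action, is therefore a functor of the pair $(Y,X^L)$. Its underlying spectrum is a finite sum of terms
\begin{equation}\label{eq:terms}
\Sigma^{-u}\,Y^{\otimes_\Z v}\otimes I^{\otimes i}\otimes X^L\otimes X^L,\qquad u\leq c-1,\quad u\leq v.
\end{equation}

Apply Lemma~\ref{lem:Beilinson} to $C/C_d$ with $\ell=d$ and $p=2d$, and let $J$ be the resulting quotient. Both $C_d$ and the fiber of $C/C_d\to J$ are $(d+1)$-connective. This gives (1), and (2) follows from the construction.

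We have $\gr^cJ=\tau_{\leq 2d-1-c}\gr^cC$. By \eqref{eq:terms}, this is unchanged if $X^L$ is replaced by $\tau_{\leq 2d-1}X^L$, so it factors through $U$. Suppose that $Y_1,\dots,Y_s$ are $c_1$-,\,\dots,\,$c_s$-connective. Every summand in the $s$th cross effect of \eqref{eq:terms} contains each $Y_l$ as a tensor factor. This cross effect is thus $(\sum c_l-c+1)$-connective. If $\sum c_l>2d-2$, it is annihilated by $\tau_{\leq 2d-1-c}$. Hence $\gr^cJ$ is small.
\end{proof}

Now apply Lemma~\ref{lem:Beilinson} to $J_{hC_2}$ with $\ell=d$ and $p=n+d$. Let $\Theta$ be the resulting quotient.

\begin{lemma}\label{lem:Theta}
\mbox{}
\begin{enumerate}
\item $\pi_nJ_{hC_2}\to\pi_n\Theta$ is an isomorphism, and these groups are annihilated by $4^d$.
\item $\Theta$ is $(n+d-1)$-truncated.
\item $\Theta/4^d$ has a finite filtration whose layers are small and $(n+d)$-truncated.
\end{enumerate}
\end{lemma}

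\begin{proof}
The fiber of $J_{hC_2}\to\Theta$ is $(n+1)$-connective. In the homotopy orbit spectral sequence, only the $2d$ groups $H_{n-j}(C_2;\pi_jJ)$ with $0\leq j\leq 2d-1$ contribute to $\pi_nJ_{hC_2}$. Each is annihilated by $2$, since $n-j>0$. This proves (1). Parts (2) and (3) follow from Lemma~\ref{lem:Beilinson}, since smallness is preserved by homotopy orbits, truncation, and smashing with a Moore spectrum.
\end{proof}

\subsection{The source}

Put $\lambda=4d(2d+1)$. For $(X,L)$ in $\cC$, the homotopy groups $\pi_a$ of $L/4^d$ lie in degrees $0$ through $2d$ and are annihilated by $2^{4d}$. We refine the Whitehead tower of $L/4^d$ to a natural filtration of length $\lambda$. For $0\leq a\leq 2d$ and $0\leq i<4d$, the term of index $4da+i$ is the pullback of $\tau_{\geq a}(L/4^d)\to\Sigma^aH\pi_a$ along the inclusion of $2^i\pi_a$. The corresponding layer is $\Sigma^aH(2^i\pi_a/2^{i+1}\pi_a)$.

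Taking colimits over $X$ gives a filtration of $X^L/4^d$. Apply Lemma~\ref{lem:Beilinson} with $\ell=\lambda$ and $p=n$, and let
\[
\Phi(X,L)\longrightarrow X^L/4^d
\]
be the resulting map $F'\to F$. The functor $\Phi$ is $(n-\lambda+1)$-connective. The map is surjective on $\pi_n$, since its cofiber is $(n-1)$-truncated.

\begin{prop}\label{prop:null}
Every natural transformation $\Phi\to\Theta/4^d$ is null.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:Theta}(3), it suffices to show that $\Map(\Phi,G\circ U)$ is contractible when $G$ is $(n+d)$-truncated and each $G(-,P)$ has weight at most $2d-2$. By \eqref{eq:adj} and \eqref{eq:UV}, this space is $\Map(\Phi\circ V,G)$.

The $j$th layer of $\Phi\circ V$ has the form
\[
(Y,P)\longmapsto\tau_{\geq n-j}\left((\Omega^\infty Y)_+\otimes\Sigma^aH\Gamma(P)\right),
\]
where $0\leq j<\lambda$, $0\leq a\leq 2d$, and $\Gamma$ is a functor to $\F_2$-vector spaces. For maps to $G$, we may truncate this layer above degree $n+d$. It is then a finite extension of suspensions of functors
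\[
(Y,P)\longmapsto\mathcal H_m(Y)\otimes_{\F_2}\Gamma(P),\qquad n-\lambda-2d<m\leq n+d.
\]
Since $\lambda+2d\leq 12d^2$, all of these values of $m$ satisfy $\alpha(m)>2d-2$.

The spectrum of maps from such a functor to $G$ is a limit of spectra
\[
\map\left(\mathcal H_m\otimes_{\F_2}\Gamma(P),\ G(-,P')\right)
\]
of natural transformations on $\cA$. After a choice of basis for $\Gamma(P)$, each of these is a product of copies of $\map(\mathcal H_m,G(-,P'))$. So each is zero by Proposition~\ref{prop:EM}.
\end{proof}

\subsection{The natural transformation}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Choose a base point for $X$. The fiber of $C(X,L)\to C(X,\tau_{\leq 2d-1}L)$ is $2d$-connective, hence $(d+1)$-connective. By Lemma~\ref{lem:suspend}, Proposition~\ref{prop:J}(1), and Lemma~\ref{lem:Theta}(1), it is enough to show that $e(\mu)$ maps to zero in $\pi_n\Theta$ for every $(X,L)$ in $\cC$. Write $\bar e$ for this image.

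Let $Z$ be the functor $(X,L)\mapsto\tau_{\geq n-\lambda}X^L$. Regard $\mu$ as an element of $\pi_nZ$. The natural composite
\[
Q(Z)\longrightarrow Q(X^L)\longrightarrow C(X,L)_{hC_2}\longrightarrow\Theta
\]
takes $\nu(\mu)$ to $\bar e$. The fiber $D(Z)$ of $Q(Z)\to Z$ is $2(n-\lambda)$-connective, and $2(n-\lambda)\geq n+d$ by \eqref{eq:large}. Since $\Theta$ is $(n+d-1)$-truncated, the composite factors through a natural transformation
\[
\theta\colon Z\longrightarrow\Theta.
\]
As $\nu(\mu)$ is a lift of $\mu$, we have $\theta(\mu)=\bar e$.

The cofiber of $Z/4^d\to X^L/4^d$ is $(n-\lambda)$-truncated, while $\Phi$ is $(n-\lambda+1)$-connective. So $\Phi\to X^L/4^d$ lifts naturally to $Z/4^d$, and the lift is still surjective on $\pi_n$. By Proposition~\ref{prop:null}, the composite
\[
\Phi\longrightarrow Z/4^d\xrightarrow{\ \theta/4^d\ }\Theta/4^d
\]
is null. Hence $\theta/4^d$ is zero on $\pi_n$, and $\bar e$ is divisible by $4^d$ in $\pi_n\Theta$. Lemma~\ref{lem:Theta}(1) now gives $\bar e=0$.
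\end{proof}

\section{The function $h(n)$}\label{sec:h}

\begin{thm}\label{thm:upper}
Let $d\geq 2$. Suppose that every integer $m$ with $n-12d^2\leq m\leq n+d$ is positive and satisfies $\alpha(m)\geq 2d-1$. Then every simply connected finite complex of dimension at most $n$ embeds up to homotopy type in $\R^{2n-d+1}$.
\end{thm}

\begin{proof}
Let $K$ be such a complex, and put $k=n-d$. Since $L_K$ is connective, Theorem~\ref{thm:vanishing} gives $e(\Sigma^k\mu_K)=0$. We have $2k\geq n+4$ by \eqref{eq:large}, so Proposition~\ref{prop:embed} applies.
\end{proof}

\begin{cor}\label{cor:main}
\mbox{}
\begin{enumerate}
\item Suppose that $\alpha(n)\geq 3$ and that $n$ is divisible by a power of $2$ greater than $3(\alpha(n)+1)^2$. Then
\[
2n-\lceil\alpha(n)/2\rceil\leq h(n)\leq 2n-\lceil\alpha(n)/2\rceil+1.
\]
\item On a set of integers $n$ of natural density one,
\[
h(n)=2n-\tfrac12\alpha(n)+O(\log\log n)=2n-\left(\tfrac14+o(1)\right)\log_2n.
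\]
\end{enumerate}
\end{cor}

\begin{proof}
In both cases the lower bound is \eqref{eq:lower}.
\begin{enumerate}
\item Put $d=\lceil\alpha(n)/2\rceil$, so that $\alpha(n)\geq 2d-1$. Let $2^j$ be the given power of $2$. Then $2^j>12d^2$. For $0\leq a\leq d$, we have $\alpha(n+a)\geq\alpha(n)$. For $1\leq a\leq 12d^2$, we have
\[
\alpha(n-a)=\alpha(n-2^j)+\alpha(2^j-a)\geq\alpha(n).
\]
So Theorem~\ref{thm:upper} applies.

\item Consider the integers $n$ with $2^{s-1}\leq n<2^s$, and let $2^j$ be the least power of $2$ that is at least $s^3$. All but a proportion $O(1/s)$ of these integers are at distance greater than $12s^2$ from every multiple of $2^j$. By Chebyshev's inequality, all but a proportion $o(1)$ satisfy $|\alpha(n)-s/2|\leq s^{2/3}$. The integers with both properties form a set of density one.

For such $n$, every $m$ with $|m-n|\leq 12s^2$ agrees with $n$ outside its last $j$ binary digits. Hence $\alpha(m)\geq\alpha(n)-j$. For large $s$, Theorem~\ref{thm:upper} applies with $d=\lfloor(\alpha(n)-j)/2\rfloor$. Finally, $j=O(\log\log n)$.\qedhere
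\end{enumerate}
\end{proof}

\begin{rmk}\label{rmk:remaining}
We do not know whether \eqref{eq:lower} is an equality for all $n$ with $\alpha(n)\geq 2$. The extra dimension in Corollary~\ref{cor:main}(1) enters in Lemma~\ref{lem:Browder}. Also, Theorem~\ref{thm:upper} loses strength when $n$ lies just below a multiple of a large power of $2$, and it says nothing when $n=2^s-1$. For $q$-connected complexes with $q\geq 2$, we have not proved an upper bound that matches Theorem~\ref{thm:lower}.
\end{rmk}

\end{document}
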